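\documentclass[a4paper,reqno,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathcal G}
\newcommand{\LL}{\mathcal L}
\newcommand{\TT}{\mathcal T}
\newcommand{\NN}{\mathcal N}
\newcommand{\VV}{\mathcal V}
\newcommand{\WW}{\mathcal W}
\newcommand{\om}{\omega}
\newcommand{\la}{\lambda}
\newcommand{\ve}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\vx}{\mathsf v}
\newcommand{\mm}{\mathsf m}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\dom}{\operatorname{dom}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Asymptotic stability of standing waves of arbitrary mass\\ for the NLS on star graphs}
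\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We study the focusing Schr\"odinger equation with nonlinearity $|\Psi|^{2\mu}\Psi$ on a star graph with $N\ge2$ edges and an attractive delta vertex. Adami, Cacciapuoti, Finco and Noja showed that for $\mu<2$ its symmetric standing waves are orbitally stable at every mass.

\noindent
For every $\mu\ge1/2$ we prove that these waves are \emph{asymptotically} stable in the energy space, at all but countably many frequencies of the orbitally stable range. We assume neither smallness of the wave nor symmetry of the perturbation, and we make no spectral or Fermi golden rule hypothesis. The result includes the line with a delta potential.

\noindent
The linearization has internal modes, which may be degenerate and may meet the continuous spectrum only through harmonics of arbitrarily high order. We show that they radiate by continuing the problem analytically to a limit where it becomes an ordinary differential equation.
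\end{abstract}

\section{Introduction}

Star graphs are the simplest networks on which a wave can branch, and the Nonlinear Schr\"odinger Equation (NLS) on them is a basic model for junctions in optics and in Bose--Einstein condensates. Existence and orbital stability of its standing waves are by now well understood (see the surveys \cite{noja,knp}). Much less is known about asymptotic stability, that is, about whether a perturbed wave sheds the perturbation and settles down. This question was already raised in \cite{noja}.

Let $\G$ consist of $N$ halflines joined at a vertex $\vx$. We consider on $\G$ the focusing NLS \eqref{nls} of power $2\mu+1$, with a delta interaction of strength $-\alpha<0$ at $\vx$. For each $\om>\alpha^2/N^2$ there is one positive stationary state $\Psi_\om$ that is the same on all edges. After the partial results of \cite{acfn-aihp,acfn-jde}, Adami, Cacciapuoti, Finco and Noja \cite{acfn} proved that $e^{i\om t}\Psi_\om$ is orbitally stable for all $\om$ when $0<\mu<2$. For general $\mu$, orbital stability holds on an interval
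$$I=(\alpha^2/N^2,\om^*),$$
with $\om^*=\infty$ if $\mu\le2$. If $\mu>2$, then $\om^*$ is finite and the waves with $\om>\om^*$ are unstable \cite{foo,acfn-jde,ag}.

We call $\Psi_\om$ \emph{asymptotically stable} if it is orbitally stable and there is $\delta>0$ with the following property. For every solution with $\|\Psi(0)-\Psi_\om\|_{H^1(\G)}<\delta$ there are a frequency $\om_+$ and a real function $\theta$ such that
\begin{equation}\label{as}
e^{-i\theta(t)}\Psi(t)\longrightarrow\Psi_{\om_+}\quad\text{as }t\to+\infty,\quad\text{uniformly on bounded subsets of }\G .
\end{equation}
By orbital stability, $\om_+$ is close to $\om$ when $\delta$ is small. Our main result is the following.

\medskip\noindent
{\bf Theorem 1.} {\em Let $N\ge2$, $\alpha>0$ and $\mu\ge1/2$. There is a countable, relatively closed set $\mathcal E\subset I$ such that $\Psi_\om$ is asymptotically stable for every $\om\in I\setminus\mathcal E$.}

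\medskip
For $1/2\le\mu<2$, the orbital stability of \cite{acfn} thus becomes asymptotic stability on an open, dense set of masses of full measure. The convergence in \eqref{as} has to be local, since the conservation laws forbid convergence in $H^1(\G)$ in general. In two situations we also obtain explicit intervals without exceptions.

\medskip\noindent
{\bf Theorem 1$'$.} (Explicit ranges) {\em Let $N\ge2$, $\alpha>0$ and $\om>\alpha^2/N^2$. Then $\Psi_\om$ is asymptotically stable if $\mu=1$ and $\om<(3+\sqrt5)\alpha^2/N^2$, and also if $0<\mu<1/2$ and $\om\le(1+\mu^2)\alpha^2/N^2$.}

\medskip
The closest earlier results concern the line, $N=2$. Small solitons were treated by Masaki, Murphy and Segata \cite{mms1} for $\mu\ge2$, and by Cuccagna and Maeda \cite{cm-delta} for lower powers. Beyond small solitons, \cite{mms2} proves asymptotic stability with scattering for $\mu>2$ and weighted data. It assumes that there are no internal modes, embedded eigenvalues or resonances, a hypothesis studied there numerically. Deift and Park \cite{dp} solved the cubic case for even data by inverse scattering. On star graphs, Li and Zhao \cite{lz} treated special nonlinearities by the dispersive method of Buslaev and Perelman. Without a potential, internal modes of the one-dimensional NLS have been handled near the cubic equation \cite{martel,rialland,cm-near}, and under spectral hypotheses when the resonance has order at most four \cite{cm-34}.

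Here the order of the resonance is unbounded. For large $\om$ there is an internal frequency $\la\ll\om$ of multiplicity $N-1$, and its first harmonic in the continuous spectrum has order $n\approx\om/\la$. The Fermi golden rule \cite{sigal,sw} (see \cite{gw} for degenerate modes) asks that this harmonic radiate. It is usually assumed, or obtained for a generic nonlinearity as in \cite{bc}. We show that a weaker condition suffices: at least one of the harmonics $n,\dots,2n-2$ radiates. We then verify this condition for the given nonlinearity. Its failure is an algebraic condition with coefficients analytic in the parameter, so it can be tested in a limit where $\la\to0$.

Several tools are borrowed. The operator identity \eqref{darboux} is due to Chang, Gustafson, Nakanishi and Tsai \cite{cgnt}, and was brought into stability theory by Martel \cite{martel0}. Refined profiles are due to Cuccagna and Maeda \cite{cm-ref}. The virial estimate is that of Kowalczyk, Martel and Mu\~noz \cite{kmm}, in the form adapted to a delta potential in \cite{cm-delta}. The limiting differential equations are relatives of the reduced dynamics in \cite{cp,hz,kp}. We replace the usual smoothing and Fermi golden rule estimates by a single compactness argument on the Fourier transform in time.

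One would like \eqref{as} for all $\mu>0$ and all $\om\in I$, and we do not prove this. We do not know whether $\mathcal E$ is empty. For $\mu<1/2$ we cover only the range of Theorem 1$'$, because further internal modes appear and the integrals that measure radiation may diverge.

Section \ref{sec:set} fixes the notation and defines the \emph{regular} frequencies. Section \ref{sec:spec} describes the spectrum of the linearization, and Section \ref{sec:jets} shows that all but countably many frequencies are regular. Section \ref{sec:prof} constructs a refined profile at a regular frequency. Section \ref{sec:stab} uses it to prove the two theorems.

\section{Setting, notation, previous results}\label{sec:set}

Each edge is a copy of $[0,\infty)$ with coordinate $x$, and $\Psi^{(k)}$ is the restriction of $\Psi$ to the $k$-th edge. Elements of $H^1(\G)$ are continuous at $\vx$. The equation is
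\begin{equation}\label{nls}
i\partial_t\Psi=H\Psi-f(\Psi),\qquad f(\Psi)=|\Psi|^{2\mu}\Psi .
\end{equation}
Here $H=-\partial_x^2$ acts on the functions of $H^1(\G)$ that are $H^2$ on each edge and satisfy $\sum_k(\Psi^{(k)})'(0)=-\alpha\Psi(\vx)$. The Cauchy problem is locally well posed in $H^1(\G)$, and mass and energy are conserved \cite{acfn-jde,ag}. We collect some further facts.

\smallskip
1. \emph{Stationary states.} Put
$$S(y)=\sech\mu y,\quad T(y)=\tanh\mu y,\quad Q=(\mu+1)^{\frac1{2\mu}}S^{\frac1\mu},\quad \phi_\om(y)=\om^{\frac1{2\mu}}Q(\sqrt\om\,y).$$
Then $Q'=-TQ$, and on each edge $\Psi_\om$ is a translate of $\phi_\om$. By scaling, we normalize the frequency under study to $1$. The free parameter is then $\zeta>0$, where
$$\Psi_1(x)=Q(y),\qquad y=x+\zeta,\qquad \tau:=T(\zeta)=\alpha/N .$$
In the original variables $\tau=\alpha/(N\sqrt\om)$. We write $Q$ also for $\Psi_1$. Symmetric functions solve the problem with $N=1$ and $\alpha=\tau$, which makes sense for every real $\zeta$.

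\smallskip
2. \emph{Mass and orbital stability.} Let $M(\om)$ be the mass of $\Psi_\om$ on one edge, and let $\mm(y)=\int_y^\infty Q^2$. Differentiation gives
\begin{equation}\label{beta}
M'(\om)=\frac{\om^{\frac1\mu-\frac32}}{2\mu}\,\beta\big(T^{-1}(\tau/\sqrt\om)\big),\qquad
\beta:=(2-\mu)\mm+\frac{TQ^2}{S^2},\qquad \beta'=2(\mu-1)\frac{Q^2}{S^2}.
\end{equation}
If $\mu\le1$, then $\beta>0$ on $\R$, and we set $\zeta_c=-\infty$. If $\mu>1$, then $\beta$ increases and has one simple zero $\zeta_c$, which has the sign of $\mu-2$. At $\zeta=\zeta_c$ we have $M''(1)\neq0$ unless $\mu=2$. The interval $I$ corresponds to $\zeta>\max(0,\zeta_c)$. There $M'(1)>0$, and $\Psi_1$ is orbitally stable in $H^1(\G)$ \cite{acfn,foo,ag,gss}.

\smallskip
3. \emph{Linearization.} Let $\sigma_3=\mathrm{diag}(1,-1)$ and
$$\LL_\om(\ell)=H+\om+\ell\sigma_3-\Psi_\om^{2\mu}\begin{pmatrix}\mu+1&\mu\\ \mu&\mu+1\end{pmatrix},\qquad \LL=\LL_1 .$$
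With $X=a+b$ and $Y=b-a$, the equation $\LL(\ell)(a,b)=0$ reads on each edge
\begin{equation}\label{XY}
L_+X=\ell Y,\quad L_-Y=\ell X,\qquad L_-=-\partial^2+1-(\mu+1)S^2,\quad L_+=L_--2\mu(\mu+1)S^2 .
\end{equation}
The symmetric part of a solution satisfies the \emph{Robin} conditions $X'=-\tau X$, $Y'=-\tau Y$ at $y=\zeta$. The differences between edges satisfy the \emph{Dirichlet} conditions $X=Y=0$ there. An \emph{internal frequency} is a number $\ell\in(0,1)$ for which $\LL(\ell)$ has a kernel in $L^2$. A \emph{resonance} is a nonzero bounded solution of $\LL(1)\phi=0$, vertex conditions included. Exchanging $a$ and $b$ changes $\ell$ into $-\ell$.

\smallskip
4. \emph{Weighted spaces.} Let $E_r$ be the space of functions that are continuous on each edge and $O(e^{-rx})$. We regard $\LL(\ell)$ as a map into $E_r$, defined on functions with two derivatives in $E_r$. On an edge, it has a basis of solutions asymptotic to those of its constant coefficient part. We call $\sqrt{1\pm\ell}$ its \emph{exponents}. Variation of constants gives two standard facts for $r>0$.
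\begin{itemize}
\item[(a)] On one edge, with no boundary condition, $\LL(\ell)$ is onto $E_r$ if $r$ is not an exponent. The dimension of its kernel is the number of real exponents larger than $r$.
\item[(b)] On $\G$, let $|\ell|\ne1$ and let $r$ be smaller than all real exponents. Then the range of $\LL(\ell)$ consists of the functions orthogonal to all bounded solutions of $\LL(\ell)\phi=0$.
\end{itemize}

The next notion describes an oscillation of frequency $\la$ whose first $K$ harmonics do not radiate. It arises by treating $e^{-it}\Psi$ and its conjugate as independent functions $u,v$ of $z=e^{i\la t}$. Let $D=z\partial_z$.

\begin{definition}
A \emph{jet} of frequency $\la$ and order $K$ is a pair $u=Q+\sum_{m=1}^Ku_mz^m$, $v=Q+\sum_{m=1}^Kv_mz^m$, with complex, exponentially decaying coefficients $u_m,v_m\in\dom H$, such that
\begin{equation}\label{jet}
(H+1+\la D)u=(uv)^\mu u,\qquad (H+1-\la D)v=(uv)^\mu v \pmod{z^{K+1}}.
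\end{equation}
It is \emph{trivial} if $u=v=Q$.
\end{definition}

At order $m$, \eqref{jet} reads $\LL(m\la)(u_m,v_m)=G_m$. The source $G_m$ is a combination of terms
\begin{equation}\label{source}
Q^{2\mu+1-k}w_{m_1}\cdots w_{m_k},\qquad k\ge2,\quad m_1+\dots+m_k=m,\quad w_{m_i}\in\{u_{m_i},v_{m_i}\}.
\end{equation}

\begin{definition}
A value $\zeta>\max(0,\zeta_c)$ is \emph{regular} if the following hold.
\begin{itemize}
\item[\rm(R1)] There is no resonance.
\item[\rm(R2)] The number $1$, the Dirichlet internal frequencies and the Robin internal frequencies are linearly independent over $\mathbb Q$.
\item[\rm(R3)] If $\la$ is an internal frequency and $(n-1)\la<1<n\la$, then every jet of frequency $\la$ and order $2n-2$ is trivial.
\end{itemize}
\end{definition}

\section{Spectrum of the linearization}\label{sec:spec}

Let $A=\partial+T$ and $A^*=-\partial+T$, so that $L_-=A^*A$. Define
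$$L_2=AA^*=-\partial^2+1+(\mu-1)S^2,\qquad L_3=L_2-2\mu(\mu-1)S^2=-\partial^2+1-(\mu-1)(2\mu-1)S^2 .$$
We use the following identity from \cite{cgnt}, which can be checked by expanding both sides:
\begin{equation}\label{darboux}
AL_+A^*=A^*L_3A .
\end{equation}

\begin{lemma}\label{lem:darboux}
For $\ell>0$, the formulas $h=A^2Y$, $g=L_3h/\ell$ define a bijection from the solutions of \eqref{XY} onto those of
\begin{equation}\label{gh}
L_3h=\ell g,\qquad L_2g=\ell h .
\end{equation}
It preserves boundedness and exponential decay, and $A^*g=\ell AY$. The Robin conditions become $g'=\tau g$, $h'=\tau h$ at $y=\zeta$.
\end{lemma}

\begin{proof}
Put $w=AY$. Then $A^*w=\ell X$, and \eqref{darboux} gives $A^*L_3h=\ell^2w$. Hence $A^*g=\ell w$ and $L_2g=\ell h$. The inverse map is $w=A^*g/\ell$, $X=A^*w/\ell$, $Y=L_+X/\ell$. Finally $A^*h=L_-w=\ell AX-2\mu S^2AY$. So $AX=AY=0$ at $\zeta$ if and only if $A^*g=A^*h=0$ there.
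\end{proof}

\begin{lemma}\label{lem:emb}
Let $\mu>0$. If $\zeta>0$ and $\ell\ge1$, then $\LL(\ell)$ has no kernel in $L^2$. Resonances occur for at most finitely many $\zeta>0$.
\end{lemma}

\begin{proof}
For $\ell\ge1$ the decaying solutions of \eqref{gh} form a one-dimensional space. We look for a generator
$$(g,h)=\sum_{k\ge0}(g_k,-h_k)S^{\rho_k/\mu},\qquad \rho_k=\sqrt{1+\ell}+2\mu k,\quad g_0=h_0=1 .$$
Let $c_k=\rho_k(\rho_k+\mu)+\mu-1>0$, $d_k=c_k-2\mu(\mu-1)$ and $e_k=\ell/(\rho_k^2-1)$. The equations become
$$\binom{g_{k+1}}{h_{k+1}}=\frac1{(\rho_{k+1}^2-1)(1-e_{k+1}^2)}\begin{pmatrix}1&e_{k+1}\\ e_{k+1}&1\end{pmatrix}\binom{c_kg_k}{d_kh_k}.$$
The series converges for $y>0$. We claim that every $g_k$ is positive. This is clear if $\mu\le1$, since then $d_k>0$.

If $\mu>1$, put $t_k=\sum_{j>k}e_j$. Since $e_j\le\ell/(2\mu j)^2$, we have $t_0\le\ell/(2\mu^2)$. Also $c_0>\ell$ and $d_0>-2\mu^2$. So the inequalities
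$$g_k>0,\qquad c_kg_k+t_kd_kh_k>0$$
hold for $k=0$. If they hold for $k$, the recursion gives $g_{k+1}>0$ and $g_{k+1}+t_{k+1}h_{k+1}>0$. As $0<d_{k+1}<c_{k+1}$, they hold for $k+1$. This proves the claim.

It follows that $g>0>g'$ for $y>0$. Thus $AY=A^*g/\ell>0$ and $Y=-Q\int_y^\infty AY/Q<0$, so neither boundary condition can hold.

For $\ell=1$, the bounded solutions $(a,b)$ on an edge have a basis asymptotic to $e^{-\sqrt2y}(1,0)$ and $(0,1)$. The Dirichlet and Robin determinants of this basis are analytic in $\zeta\in\R$ and nonzero for large $\zeta$. They therefore have finitely many positive zeros.
\end{proof}

\begin{proposition}\label{prop:modes}
Let $\mu\ge1/2$. For $\zeta>\max(0,\zeta_c)$, every internal frequency belongs to one of the following two branches of simple eigenvalues of the halfline problems. Each branch is analytic, takes values in $(0,1)$, and tends to $0$ at the left endpoint of its interval.
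\begin{itemize}
\item[\rm(i)] A nondecreasing Dirichlet branch $\la_D$ on an interval $(0,\zeta_D)$.
\item[\rm(ii)] If $\mu\ne1$, a Robin branch $\la_R$ on an interval $(\zeta_c,\zeta_R)$. It is nondecreasing if $\mu>1$. If $\mu<1$, then $\la_R>1/2$ for $\zeta\ge0$, and $\la_R\asymp Q(\zeta)^{1+\mu}$ as $\zeta\to-\infty$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $P_1,P_2$ be positive definite Schr\"odinger operators on $(\zeta,\infty)$, with potentials tending exponentially to $1$. Put
\begin{equation}\label{ray}
\la=\inf_{\langle g,h\rangle>0}\frac{\langle P_1h,h\rangle+\langle P_2g,g\rangle}{2\langle g,h\rangle}
=\inf_{\langle g,h\rangle>0}\frac{\langle P_1h,h\rangle^{1/2}\langle P_2g,g\rangle^{1/2}}{\langle g,h\rangle}.
\end{equation}
The system $P_1h=\ell g$, $P_2g=\ell h$ has no eigenvalue in $(0,\la)$. If $\la<1$, then $\la$ is an eigenvalue. Since the system is cooperative, it is simple with $g,h>0$, and so it is analytic in $\zeta$. Two independent eigenfunctions with eigenvalues in $(0,1)$ span a plane on which
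$$\mathfrak q=\langle P_1h,h\rangle+\langle P_2g,g\rangle-2\langle g,h\rangle$$
is negative definite. Hence there is at most one such eigenvalue if $\mathfrak q\ge0$ on a hyperplane.

The function $T$ is a positive solution of $-T''=2\mu^2S^2T$ on $(0,\infty)$. Since $1-\mu\le2\mu^2$ and $(\mu-1)(2\mu-1)\le2\mu^2$, it follows that
\begin{equation}\label{hardy}
L_2\ge1,\quad L_3\ge1\qquad\text{on }H^1_0(0,\infty).
\end{equation}

(i) On $H^1_0(0,\infty)$ we have $L_-\ge L_+\ge0$, and $Q'$ is the ground state of $L_+$. So \eqref{ray} applies to $L_\pm$ for $\zeta>0$. The resulting $\la_D$ is nondecreasing in $\zeta$. Testing with a translate of $Q'$ shows that $\la_D\to0$ as $\zeta\to0$.

To count eigenvalues, extend $X,Y\in H^1_0(\zeta,\infty)$ by zero and then oddly to $\R$. Write $X=A^*w$ with $w=L_2^{-1}AX$, which is even. Impose the single condition $w\perp Q$. Then $w=A^*k$ with $k$ odd, and $h=Aw=L_2k$ is odd. By \eqref{hardy} and \eqref{darboux},
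$$\|w\|^2=\langle L_2k,k\rangle\le\|h\|^2\le\langle L_3h,h\rangle=\langle L_+X,X\rangle .$$
Hence $2\langle X,Y\rangle=2\langle w,AY\rangle\le\langle L_+X,X\rangle+\langle L_-Y,Y\rangle$, that is, $\mathfrak q\ge0$.

(ii) We use Lemma \ref{lem:darboux}. With the new boundary condition, the form of $L_2$ is $\|A^*g\|^2$, which is positive definite. So is that of $L_3$ if $\mu\le1$. If $\mu>1$, the decaying solution of $L_3h=0$ is
$$h_0=Q-(2-\mu)T\mm/Q,\qquad\text{and}\qquad A^*h_0=\mu S^2\beta/Q .$$
Thus $L_3$ has a kernel only at $\zeta=\zeta_c$. It is positive for large $\zeta$, hence for all $\zeta>\zeta_c$. Define $\la_R$ by \eqref{ray}.

For $\zeta\ge0$ the boundary term $\tau(g^2+h^2)(\zeta)$ in $\mathfrak q$ is nonnegative. Moreover, one of the potentials of $L_2,L_3$ is at least $1$, and both equal $1$ if $\mu=1$. By \eqref{hardy}, $\mathfrak q\ge0$ on one of the hyperplanes $g(\zeta)=0$, $h(\zeta)=0$, and everywhere if $\mu=1$. This gives the count.

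Let $\mu>1$. Testing with $h_0$ shows that $\la_R\to0$ as $\zeta\to\zeta_c$. Extending positive $g,h$ to the left by multiples of $1/Q$ decreases the quotient \eqref{ray}. So $\la_R$ is nondecreasing.

Let $\mu<1$. For $g=h$ we have $\mathfrak q=2\int g'^2+2\tau g(\zeta)^2-2(1-\mu)^2\int S^2g^2$. Taking $g$ slowly decaying shows that $\la_R<1$ for $\zeta\le0$. For $\zeta\ge0$ we have $L_2\ge\mu$ and $L_3\ge1$, so $\la_R\ge\sqrt\mu>1/2$. If moreover $\la_R<1$, then
$$(-\partial^2+1+\la_R)(g-h)=(1-\mu)S^2\big(g+(2\mu-1)h\big)>0,$$
so $g\ge h$. Differentiating \eqref{ray} at fixed $x$, we get
$$2\langle g,h\rangle\la_R'=\mu S(\zeta)^2(g^2+h^2)(\zeta)+(1-\mu)\int|(S^2)'|\big(g^2-(2\mu-1)h^2\big)>0 .$$
Hence $\{\la_R<1\}$ is an interval.

Finally let $\zeta\to-\infty$ and $\epsilon=Q(\zeta)$. We have $L_3\ge1-\tau^2\asymp\epsilon^{2\mu}$. The formula $g=Q^{-1}\int_y^\infty QA^*g$ gives $\|g\|\le C\epsilon^{-1}\|A^*g\|$. Thus $\la_R\ge c\,\epsilon^{1+\mu}$. For the upper bound, take $g=h=1/Q$, cut off on $[0,1]$. Then $\|g\|^2\asymp\epsilon^{-2}$, $\langle L_2g,g\rangle=O(1)$ and $\langle L_3g,g\rangle=O(\epsilon^{2\mu-2})$.
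\end{proof}

\begin{remark}\label{rem:T}
The kernel of $\LL(0)$ is spanned by $(Q,-Q)$. Indeed, the decaying solutions of $L_-Y=0$ and $L_+X=0$ on an edge are multiples of $Q$ and $Q'$, and $Q'$ satisfies neither boundary condition.

Let $\TT$ be the complex span of $(Q,-Q)$, of $(\partial_\om\Psi_\om,\partial_\om\Psi_\om)|_{\om=1}$, and of the kernels of $\LL(\pm\la)$ for all internal frequencies $\la$. The form $\langle\sigma_3\cdot,\cdot\rangle$ is nondegenerate on $\TT$, because $M'(1)\ne0$ and $\la\langle X,Y\rangle=\|AY\|^2>0$ for an internal mode. The operator $\sigma_3\LL(\ell)$ maps $\TT$ into itself, bijectively if $|\ell|\ge1$. Under (R1), Lemma \ref{lem:emb} shows that every solution of $\LL(\ell)\phi=0$ with $\ell\in\R$ and $\phi'\in L^2$ belongs to $\TT$.
\end{remark}

\section{Nonexistence of jets}\label{sec:jets}

\begin{proposition}\label{prop:gen}
If $\mu\ge1/2$, all but countably many $\zeta>\max(0,\zeta_c)$ are regular.
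\end{proposition}

The proof occupies this section. Fix a branch $\la=\la(\zeta)$ and an integer $n\ge2$, and put $K=2n-2$. On the Robin branch we consider only symmetric jets, so that $N=1$ and $\zeta$ may be negative. On the Robin branch with $\mu<1$ only $n=2$ is needed. By Proposition \ref{prop:modes}, the set
$$Z=\{\zeta:\ (n-1)\la(\zeta)<1\}$$
is then an interval, and $\la\to0$ at its left endpoint. On $Z$ we have $K\la<2$.

\subsection{Analytic continuation}

For $\zeta\in Z$, call a jet of order $K$ \emph{silent} if $(u_m,v_m)\in E_{r_m}$ for all $m$, where
$$r_m=1-m\la\quad(m<n),\qquad r_m=\min(1,2-m\la)\quad(n\le m\le K).$$
In both cases $r_m>0$ and $1-m\la\le r_m\le2-m\la$. Suppose that the coefficients of order less than $m$ satisfy this condition. Since $2\mu+1\ge2$, \eqref{source} shows that $G_m\in E_{2-m\la}\subset E_{r_m}$.

If $n\la>1$, no exponent of $\LL(m\la)$ lies in $(0,r_m]$. By induction, every jet is then silent. For small $\la$, on the other hand, silence says that $v_n,\dots,v_K$ do not contain the tails $e^{-\sqrt{1-m\la}\,x}$.

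\begin{lemma}\label{lem:cont}
The set of $\zeta\in Z$ that admit a nontrivial silent jet is either discrete or all of $Z$.
\end{lemma}

\begin{proof}
Fix $\zeta_0\in Z$ and freeze the rates $r_m$ at their values for $\zeta_0$. No rate is an exponent, so for $\zeta$ near $\zeta_0$ the induction above shows that this does not change the notion of silent jet.

By item 4(a) of Section \ref{sec:set}, on each edge $\LL(m\la)$ is an analytic family of surjective operators between fixed spaces. It therefore has a right inverse and a basis of its kernel, both analytic in $\zeta$. Solving order by order, we parametrize all silent solutions on the edges by finitely many complex numbers. We give weight $m$ to those introduced at order $m$. The jet is trivial exactly when all of them vanish.

The vertex conditions are weighted homogeneous polynomial equations in these parameters, with coefficients analytic in $\zeta$. They become homogeneous if each parameter of weight $m$ is written as an $m$-th power. By elimination theory, they have a nonzero solution if and only if finitely many polynomials in their coefficients vanish. So our set is a real analytic subset of the interval $Z$.
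\end{proof}

It remains to exclude nontrivial silent jets along a sequence of $\zeta$ tending to the left endpoint of $Z$. All limits below are taken along subsequences of such a sequence. All series in $z$ are understood modulo $z^{K+1}$.

\subsection{Identities and compactness}

For a jet, put $\rho=uv$, $j=u'v-uv'$ and $e=\la(vDu-uDv)$.

\begin{lemma}
The total mass $\int_\G\rho$ does not depend on $z$. On each edge,
\begin{equation}\label{I1}
\la^2D^2\int_0^\infty x\rho\,dx=\Pi(0),\qquad \Pi:=e-2u'v'+2\rho-\frac{2\rho^{\mu+1}}{\mu+1}.
\end{equation}
Moreover
\begin{equation}\label{I2}
\la D\int_\G xj=\frac{2-\mu}\mu\int_\G e+2\alpha\big(\rho(\vx)-Q(\zeta)^2\big).
\end{equation}
In particular, if $\mu=2$,
\begin{equation}\label{I3}
\la^2D^2\int_\G x^2\rho=-4\alpha\big(\rho(\vx)-Q(\zeta)^2\big).
\end{equation}
\end{lemma}

\begin{proof}
From \eqref{jet} we obtain the local laws $\la D\rho=j'$ and $\la Dj=\Pi'$. These give mass conservation and \eqref{I1}, and they show that \eqref{I2} implies \eqref{I3}.

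Let $\equiv$ denote equality up to a constant, and let $V=\int_\G\rho^{\mu+1}$. Conservation of energy reads $\int u'v'\equiv\alpha\rho(\vx)+V/(\mu+1)$. Multiplying \eqref{jet} by $v$ and $u$ then gives $\int e\equiv2\mu V/(\mu+1)$. Hence
$$\la D\int xj=-\int\Pi\equiv-\int e+2\alpha\rho(\vx)+\frac{4V}{\mu+1}.$$
Both sides of \eqref{I2} vanish at $z=0$, so \eqref{I2} follows.
\end{proof}

For $w=\sum_{m=1}^Kw_mz^m$ define
$$\|w\|_K=\max_m\,\sup_{\G}\ e^{-my_+/(4K)}\,\frac{|w_m|+|w_m'|}{Q(y)} .$$
For small $\la$, a silent jet has finite \emph{size} $s=\|u-Q\|_K+\|v-Q\|_K$. Replacing $z$ by a multiple of $z$, we can give a nontrivial jet any size we like.

\begin{lemma}\label{lem:comp}
Consider nontrivial silent jets of bounded size, with $\zeta$ tending to the endpoint. There are series $a,\vt$ on each edge, without constant term and not all zero, for which the following limits hold in the norm $\|\cdot\|_K$.
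\begin{itemize}
\item[\rm(i)] If $s$ has a positive limit, then $u\to e^{\vt}Q(y-a)$ and $v\to e^{-\vt}Q(y-a)$. The coefficients of orders $n,\dots,K$ of $e^{a-\vt}$ vanish.
\item[\rm(ii)] If $s\to0$, then $(u-Q)/s\to\vt Q-aQ'$ and $(v-Q)/s\to-\vt Q-aQ'$. The coefficients of orders $n,\dots,K$ of $a-\vt$ vanish.
\end{itemize}
The same convergence holds for eigenfunctions, viewed as jets of order one.
\end{lemma}

\begin{proof}
By \eqref{source}, $v_m''-(1-m\la)v_m=O(sQ^{2\mu+1}e^{y_+/4})$, and the same holds for $u_m$ with $1+m\la$. This gives compactness of the coefficients divided by $s$ in $C^1_{\loc}$. For $y\ge1$ it also gives
$$v_m=d_me^{-\sqrt{1-m\la}\,y}+O(se^{-7y/4}),\qquad d_m=O(s),$$
with similar formulas for $u_m$ and the derivatives. So large $y$ contribute little to the norm. For $m\ge n$, silence means $d_m=0$, and the bound $O(e^{-7y/4})$ passes to the limit.

When $\zeta\to-\infty$ we must also control negative $y$. There $(Q^2(u_m/Q)')'=O\big(sQ^2(\la+Q^{2\mu})\big)$, and $(u_m/Q)'$ vanishes at $\zeta$. So the oscillation of $u_m/(sQ)$ on $[\zeta,-L]$ is $O(\la|\zeta|+e^{-2\mu L})$, and likewise for $v_m$. Since $\la|\zeta|\to0$, the convergence holds in norm, and the limit is nontrivial.

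The limit solves \eqref{jet} with $\la=0$ in case (i), and its linearization in case (ii). The decaying solutions of the linearization are spanned by $(Q,-Q)$ and $(Q',Q')$. By induction on the order, the limit has the stated form. The claims on the coefficients follow by reading off the term $e^{-y}$ in the limit of $v$.
\end{proof}

\subsection{The Robin branch}

\begin{lemma}\label{lem:R}
On the Robin branch there is no nontrivial silent jet for $\zeta$ near $\zeta_c$. If $\mu>1$, then $\la_R^2/(\zeta-\zeta_c)$ has a positive limit at $\zeta_c$. If $\mu=2$, then $\la_R^2/\tau\to128/\pi^3$.
\end{lemma}

\begin{proof}
\emph{Case $\mu<1$.} Here $n=K=2$, $\zeta\to-\infty$, and $\la\asymp\epsilon^{1+\mu}$ with $\epsilon=Q(\zeta)$. Take $s=1$. We have $\la D\int j=-\Pi(0)=O(\epsilon^2)$, so \eqref{I2} gives
$$D\int yj=\frac{2-\mu}\mu\int(vDu-uDv)+O(|\zeta|\epsilon^2/\la).$$
The error tends to zero because $\mu<1$, and $j\to0$. Hence $\vt=0$.

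At the vertex we have $u'v'=\tau^2\rho$, $\rho/\epsilon^2\to e^{-2a}$ and $e=O(\la\epsilon^2)=o(\epsilon^{2+2\mu})$. Also $1-\tau^2=\epsilon^{2\mu}/(\mu+1)$. Divide \eqref{I1} by $\epsilon^{2+2\mu}$ and use mass conservation to replace $x$ by $y$. In the limit,
$$c\,D^2a=e^{-2a}(1-e^{-2\mu a})=2\mu\big(a-(2+\mu)a^2+\cdots\big),$$
where $c$ is a fixed multiple of $\lim\la^2/\epsilon^{2+2\mu}$. The same argument applied to the eigenfunction gives $c=2\mu$. So $a_2=-(2+\mu)a_1^2/3$, and $a_1\ne0$ because $a\neq0$. The second coefficient of $e^a$ is $-(1+2\mu)a_1^2/6\ne0$, which contradicts Lemma \ref{lem:comp}.

\smallskip
\emph{Case $\mu>1$.} Write $u=e^{\vt}(X-Y)$ and $v=e^{-\vt}(X+Y)$, choosing the series $\vt$ so that $\int QY=0$. Put $\Omega=\la D\vt$ and $X=\Psi_{1+\Omega}+\xi$. Then $\rho=X^2-Y^2$, and \eqref{jet} becomes
$$(H+1+\Omega-\rho^\mu)X=\la DY,\qquad (H+1+\Omega-\rho^\mu)Y=\la DX .$$
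Near $\zeta_c$, the Robin realization of $L_+$ is invertible, and that of $L_-$ is invertible on $Q^\perp$. This remains true in the weighted norms.

Let $|\Omega|\le1$ be the largest modulus of a coefficient of $\Omega$. Induction on the order gives $Y=O(\la|\Omega|)$ and $\xi=O(\la^2|\Omega|)$. In particular $\Omega\ne0$ for a nontrivial jet. Let $\Lambda=\partial_\om\Psi_\om|_{\om=1}$, so that $L_+\Lambda=-Q$. If $|\Omega|\to0$, then
$$L_-Y=\la(D\Omega)\Lambda+o(\la|\Omega|),\qquad L_+\xi=\la DY+o(\la^2|\Omega|).$$
At $\zeta_c$ we have $\Lambda\perp Q$, and we put $\kappa=\langle\Lambda,L_-^{-1}\Lambda\rangle>0$. Then
$$\int Q\xi=-\int\Lambda L_+\xi=-\kappa\la^2D^2\Omega+o(\la^2|\Omega|).$$
Conservation of mass now reads
\begin{equation}\label{fold}
M(1+\Omega)-M(1)=2\kappa\la^2D^2\Omega+o(\la^2|\Omega|).
\end{equation}
For the eigenfunction this gives $M'(1)\sim2\kappa\la^2$. By \eqref{beta}, $\la^2/(\zeta-\zeta_c)$ has a positive limit.

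If $\mu\ne2$, normalize $|\Omega|=\la^2$. The limit $W\ne0$ of $\Omega/\la^2$ solves $D^2W=W+cW^2$, with $c=M''(1)/(4\kappa)\ne0$. Thus $W_1\ne0$, and each $W_m$ is a positive multiple of $c^{m-1}W_1^m$. But $(v-Q)/\la\to-(D^{-1}W)Q$, which contradicts Lemma \ref{lem:comp}(ii).

If $\mu=2$, then $\zeta_c=0$, and all derivatives of $M$ are $O(\tau)=O(\la^2)$. Normalize $|\Omega|=\la$. The limit $W$ of $\Omega/\la$ solves $D^2W=W$. So $v\to e^{-cz}Q$ with $c\ne0$, which contradicts Lemma \ref{lem:comp}(i).

Finally, for $\mu=2$ we have
\begin{equation}\label{quintic}
\mm(0)=\frac\pi4Q(0)^2,\qquad J:=\int_0^\infty y^2Q^2=\frac{\pi^3}{64}Q(0)^2 .
\end{equation}
At $\zeta=0$ we have $L_-(y^2Q)=-8\Lambda$, so $\kappa=J/16$. Together with $M'(1)\sim\tau Q(0)^2/4$, this gives $\la_R^2/\tau\to128/\pi^3$.
\end{proof}

\subsection{The Dirichlet branch}

\begin{lemma}\label{lem:D}
On the Dirichlet branch there is no nontrivial silent jet for small $\zeta>0$. Moreover
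\begin{equation}\label{laD}
\la_D^2/\tau\longrightarrow4\mu Q(0)^2/\mm(0)\qquad(\zeta\to0).
\end{equation}
\end{lemma}

\begin{proof}
We use $Q''(0)=-\mu Q(0)$ and $\int_0^\infty x(-2QQ')=\mm(0)$. The eigenfunction vanishes at the vertex, so on an edge its normalized limit is a multiple of $(Q',Q')$. At order one, \eqref{I1} reads
$$\la^2\int xQ(u_1+v_1)=2\tau Q(\zeta)(u_1'+v_1')(0).$$
Passing to the limit gives \eqref{laD}. If $\mu=2$, the limit is $32/\pi$, and so
\begin{equation}\label{ratio}
\la_R/\la_D\longrightarrow2/\pi .
\end{equation}
Now suppose that nontrivial silent jets exist. We examine them first at size $\tau$, and then at size $1$.

\smallskip
\emph{Step 1: size $\tau$.} Take $s=\tau$ in Lemma \ref{lem:comp}(ii). The vertex conditions show that $\vt$ is the same on all edges and that $\sum_ka^{(k)}=0$.

We claim that $\vt=0$. If $\mu\ne2$, divide \eqref{I2} by $\la\tau$. Since $j/\tau\to0$ and $\tau/\la\to0$, we get $D\vt=0$. If $\mu=2$, let $\bar X$ and $\bar Y$ be the averages over the edges of $(u+v)/2-Q$ and $(v-u)/2$. They satisfy the Robin conditions, and $L_+\bar X=\la D\bar Y+O(\tau^2)$. Hence $\bar X/(\la\tau)\to(D\vt)\,\partial_\om\phi_\om|_{\om=1}$. Dividing \eqref{I3} by $\la\tau^2$ and using \eqref{quintic}, we get $\pi^2D^3\vt=4D\vt$. So again $\vt=0$.

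At the vertex, the derivatives of $u^{(k)}$ and $v^{(k)}$ now equal $-\tau Q(0)(1-\mu a^{(k)})+o(\tau)$. All terms of $\Pi(0)$ except $-2u'v'$ are the same on every edge. Subtract \eqref{I1} on two edges and divide by $\tau^2$. By \eqref{laD},
\begin{equation}\label{HH}
D^2(a^{(k)}-a^{(l)})=\Big(1-\frac\mu2(a^{(k)}+a^{(l)})\Big)(a^{(k)}-a^{(l)})\pmod{z^{2n-1}}.
\end{equation}
By silence, each $a^{(k)}$ is a polynomial of degree at most $n-1$. Therefore \eqref{HH} is an exact identity of polynomials. If $a^{(k)}\ne a^{(l)}$, comparing degrees gives $a^{(k)}+a^{(l)}=0$, and then $a^{(k)}$ is a multiple of $z$.

The $a^{(k)}$ have sum zero and are not all zero. So for some $c\ne0$ half of them equal $cz$, and the other half equal $-cz$. If $N$ is odd, this is already a contradiction.

\smallskip
\emph{Step 2: reduction to two edges.} Suppose that $a^{(k)}=a^{(l)}=\pm cz$, but that the jets on these two edges differ along a subsequence. Let $\delta$ be the norm of their difference. The difference solves the linearized equations with sources of size $O(\tau\delta)$, and it vanishes at the vertex. By the proof of Lemma \ref{lem:comp}, the difference divided by $\delta$ converges to $-b\,(Q',Q')$, for a series $b\ne0$ with $b_n=0$.

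Subtracting \eqref{I1} and dividing by $\tau\delta$ gives $D^2b=(1\mp\mu cz)b$, that is, $(m^2-1)b_m=\mp\mu c\,b_{m-1}$. Then $b_n=0$ forces $b=0$, a contradiction. So the jet takes only two values, each on half of the edges, and we may assume $N=2$.

\smallskip
\emph{Step 3: size $1$, $\mu\ne2$.} Take $s=1$. The vertex conditions give $\vt^{(1)}=\vt^{(2)}$ and $a^{(1)}=-a^{(2)}=:a$. Dividing \eqref{I2} by $\la$ gives $\vt=0$. The vertex conditions also turn the difference of the two identities \eqref{I1} into
\begin{equation}\label{newton}
\la^2D^2\int_0^\infty x(\rho^{(1)}-\rho^{(2)})=2\tau(\rho^{(1)}-\rho^{(2)})'(0).
\end{equation}
In the limit, $\mu D^2a=S(a)^{2/\mu}T(a)$. Since $a\ne0$, we have $a_1\ne0$. So $a$ is the truncation of the unique formal solution with this first coefficient, and that solution satisfies $\mu(Da)^2=1-S(a)^{2/\mu}$.

Rescale $z$ so that $a=ib$ with $b=z+\cdots$, and put $\sigma=\sin(b/2)$. Then
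$$4\mu(D\sigma)^2=\sigma^2-1+\exp\int_0^{2\arcsin\sigma}\Big(2\tan\mu t-\tan\frac t2\Big)dt .$$
Since $\mu\ge1/2$, all odd Taylor coefficients of the integrand are positive, as are those of $\arcsin$. Differentiating, we obtain
$$D^2\sigma=\sigma+c_3\sigma^3+c_5\sigma^5+\cdots,\qquad c_3,c_5,\ldots>0 .$$
Thus $\sigma$ is odd in $z$, and all its odd coefficients are positive. Hence every even coefficient of $\cosh a=1-2\sigma^2$ is nonzero. But $K$ is even, and by silence the $K$-th coefficients of $e^{a}$ and $e^{-a}$ vanish. This is a contradiction.

\smallskip
\emph{Step 4: size $1$, $\mu=2$.} Write $u=e^\vt\tilde u$ and $v=e^{-\vt}\tilde v$ with $\tilde u(\vx)=\tilde v(\vx)$, and put $\Omega=\la D\vt$. Normalize $\|\tilde u-Q\|_K+\|\tilde v-Q\|_K+|\Omega|=1$. The compactness argument of Lemma \ref{lem:comp} still applies. Indeed, at order $m$ the new terms $\Omega\tilde u$, $\Omega\tilde v$ involve only lower coefficients, and these decay faster than the weight of order $m$.

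In the limit $\tilde u=\tilde v=\phi_{1+\Omega}(x\mp a)$ on the two edges, with $(a,\Omega)\ne0$. By \eqref{newton}, \eqref{I3} and \eqref{quintic},
$$D^2a=a+O(a\Omega,a^3),\qquad D^2\Big(\frac{\pi^2}{2(1+\Omega)}+8a^2\Big)=4-4\sqrt{1+\Omega}\,\sech\big(2a\sqrt{1+\Omega}\big).$$
The lowest nonzero order forces $a_1\ne0$ and $\Omega_1=0$. The second order then gives $\Omega_2=12a_1^2/(\pi^2-1)\ne0$.

Even before the limit we have $\Omega_1=0$, because $\la_D\ne\la_R$ by \eqref{ratio} and so $(u_1,v_1)$ vanishes at $\vx$. Now replace $z$ by $\sqrt\la\,z$. Then $v\to e^{-\Omega_2z^2/2}Q$, whose $K$-th coefficient is nonzero. This contradicts Lemma \ref{lem:comp}(i).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:gen}]
Condition (R1) fails only on a finite set, by Lemma \ref{lem:emb}.

If (R2) fails on an uncountable set, then some nontrivial integer relation $k_0+k_1\la_D+k_2\la_R=0$ holds identically. Neither branch is constant, so $k_1k_2\ne0$. Let $\zeta\to\max(0,\zeta_c)$. If $\mu\ne2$, one branch has a square root singularity there and the other is analytic, which is impossible. If $\mu=2$, then $k_0=0$, and \eqref{ratio} contradicts the irrationality of $\pi$.

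Assume (R2). Then $m\la_R$ is never a Dirichlet eigenvalue, so by induction on $m$ every jet of frequency $\la_R$ is symmetric. By Lemmas \ref{lem:cont}, \ref{lem:R} and \ref{lem:D}, for each branch and each $n$ condition (R3) fails only on a discrete subset of $Z$.
\end{proof}

\section{The refined profile}\label{sec:prof}

Let $\mu\ge1/2$, let $\zeta$ be regular, and let $\om$ vary near $1$ with $\alpha$ fixed. List the internal frequencies $\la_j(\om)$, repeating the Dirichlet one $N-1$ times. Choose corresponding real eigenfunctions $\xi_j=(\xi_j^+,\xi_j^-)$ that form bases of the kernels and are smooth in $\om$.

From now on $z=(z_j)$ is a complex vector. A monomial $z^a\bar z^b$ has \emph{frequency} $\ell=\sum(a_j-b_j)\la_j(1)$ and \emph{weight} $w=\sum(a_j+b_j)\la_j(1)$. By (R2), $\ell\ne\pm1$. Also by (R2), the function $\ell(\om)=\sum(a_j-b_j)\la_j(\om)$ depends only on $\ell$. We put $|z|_*=\max_j|z_j|^{1/\la_j(1)}$ and $\vec h=(h,\bar h)$.

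\begin{proposition}\label{prop:prof}
There are $c>0$, $w_0<2$ and the following objects, polynomial in $z,\bar z$ and smooth in $\om$:
\begin{itemize}
\item a profile $\Phi=\Psi_\om+\sum_j(z_j\xi_j^++\bar z_j\xi_j^-)+O(|z|^2)$, with coefficients in $\dom H$ that have two derivatives in $E_{c}$;
\item a real vector field $\VV=\sum_ji\la_j(\om)(z_j\partial_{z_j}-\bar z_j\partial_{\bar z_j})+\WW$ in the variables $(\om,z)$, where $\WW$ preserves the frequency of monomials and raises their degree;
\item finitely many $\Gamma_\ell(\om,z)$, $|\ell|>1$, made of monomials of frequency $\ell$, with values in finite-dimensional spaces $W_\ell$ of compactly supported functions.
\end{itemize}
No nonzero element of $W_\ell$ has the form $\LL(\ell)\phi$ with $\phi'\in L^2$. For small $z$, the residual $R=(H+\om)\Phi-i\VV\Phi-f(\Phi)$ satisfies
\begin{equation}\label{res}
\Big|\vec R-\sum_\ell\Gamma_\ell\Big|\le C|z|_*^2e^{-cx},\qquad |\Gamma|^2:=\sum_\ell\|\Gamma_\ell\|^2\ge C^{-1}|z|_*^{2w_0}.
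\end{equation}
\end{proposition}

\begin{proof}
\emph{Construction.} We use only the finitely many monomials of weight $w<2$. To a nonconstant one we assign the rate $r=1-\sigma\min(w,1)$. Since $|\ell|\le w$, we can fix $\sigma<1$ so close to $1$ that $r<\sqrt{1-|\ell|}$ whenever $|\ell|<1$.

We determine the coefficient $\phi\in E_r$ of each monomial in $\vec\Phi$ by induction on the degree. The corresponding coefficient of the Taylor expansion of $\vec R$ is
\begin{equation}\label{homol}
\LL_\om(\ell(\om))\phi-i\sigma_3\xi+G .
\end{equation}
Here $\xi$ comes from the new coefficients of $\WW$. It is a multiple of $(\partial_\om\Psi_\om,\partial_\om\Psi_\om)$ if $\ell=0$, an element of $\ker\LL_\om(\ell(\om))$ if $\ell=\pm\la_j(1)$, and zero otherwise.

The function $G$ is known from earlier steps. Its terms coming from $\WW\Phi$ involve coefficients of smaller weight, so they lie in $E_r$. Its terms coming from $f$ have the form \eqref{source} and decay at the rate $2-\sigma w>r$, up to a small loss when $\om\ne1$. So $G\in E_r$, smoothly in $\om$.

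If $|\ell|<1$, item 4(b) of Section \ref{sec:set} and Remark \ref{rem:T} give unique $\xi$ and $\phi\perp\ker\LL(\ell)$ that make \eqref{homol} vanish. If $|\ell|>1$, then $\LL(\ell)$ is injective by Lemma \ref{lem:emb}. By 4(b), its range has a finite-dimensional complement $W_\ell$ made of compactly supported functions. There is then a unique $\phi$ for which \eqref{homol} lies in $W_\ell$, and this value defines the coefficient of $\Gamma_\ell$.

In both cases we invert an operator that is an isomorphism at $\om=1$, so the result is smooth in $\om$. We choose $W_{-\ell}$ to be the image of $W_\ell$ under $(a,b)\mapsto(\bar b,\bar a)$. By uniqueness, the two components are then conjugate and $\VV$ is real. If $\LL(\ell)\phi\in W_\ell$ and $\phi'\in L^2$, then $\phi$ decays like $e^{-\sqrt{1+|\ell|}\,x}$. So $\LL(\ell)\phi$ is in the range, and it vanishes.

\smallskip
\emph{Remainder.} Fix $\sigma'\in(\sigma,1)$ and put $t=|z|_*e^{\sigma'x}$. For $\om$ near $1$, a term of weight $w$ in $\Phi$ is $O(\Psi_\om t^w)$. Where $t$ is small, the power series of $f(\Phi)$ converges, and its terms of weight at least $2$ sum to
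$$O(\Psi_\om^{2\mu+1}t^2)=O(|z|_*^2e^{-cx}).$$
Where $t$ is bounded below, the terms of weight less than $2$ obey the same bound. In that region $|\Phi|\le C|z|_*e^{-cx}$ by the choice of the rates, so $|f(\Phi)|\le C|\Phi|^2$ obeys it too. The omitted terms of $\WW\Phi$ have weight at least $2$. This proves the first inequality in \eqref{res}.

\smallskip
\emph{Lower bound.} Let $\la$ be an internal frequency with $(n-1)\la<1<n\la$, and let $z'$ be the group of variables with this frequency. By (R2), for $n\le m\le2n-2$,
$$\Gamma_{m\la}(\om,z)=\Gamma^0_m(z')+O\big((|\om-1|+|z|^2)|z'|^m\big),$$
where $\Gamma^0_m$ is holomorphic and homogeneous of degree $m$.

Suppose that all these $\Gamma_m^0$ vanish at some $z'\ne0$. In $\vec\Phi$ at $\om=1$, keep the terms that are holomorphic of degree at most $2n-2$ in this group and free of the other variables. Evaluate them on the complex line through $z'$. By (R2), $\WW$ does not contribute to their equations. We obtain a nontrivial jet of order $2n-2$, contrary to (R3).

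By homogeneity and compactness of the sphere, $|\Gamma|\ge C^{-1}|z'|^{2n-2}$. Since $(2n-2)\la<2$, the second inequality in \eqref{res} follows.
\end{proof}

If there are no internal frequencies, we take $\Phi=\Psi_\om$ and $R=\Gamma=0$. This requires only $\mu>0$.

\section{Asymptotic stability}\label{sec:stab}

\begin{proposition}\label{prop:main}
Let $\zeta$ be regular. Assume that $\mu\ge1/2$, or that $\mu>0$ and there are no internal frequencies. Then $\Psi_1$ is asymptotically stable.
\end{proposition}

By orbital stability, Remark \ref{rem:T} and the implicit function theorem, a solution that starts near $\Psi_1$ can be written for all $t\ge0$ as
$$\Psi=e^{i\theta}\big(\Phi(\om,z)+\eta\big),\qquad \Im\int\eta\,\bar h=0\quad\text{for }h=i\Phi,\ \partial_\om\Phi,\ \partial_{\Re z_j}\Phi,\ \partial_{\Im z_j}\Phi .$$
The parameters are $C^1$ in $t$, and $\ve=\sup_t(\|\eta\|_{H^1}+|z|+|\om-1|)$ is as small as we wish. Put $\chi=(\dot\theta-\om,\ \dot\om-\VV\om,\ \dot z-\VV z)$. Then
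\begin{equation}\label{eta}
i\partial_t\eta=(H+\dot\theta)\eta-f(\eta)+F,\qquad F=R-i\Xi-\big[f(\Phi+\eta)-f(\Phi)-f(\eta)\big].
\end{equation}
Here $\Xi=i(\dot\theta-\om)\Phi+\partial_t\Phi-\VV\Phi$ is the combination of the functions $h$ with coefficients $\chi$. Decreasing $c$ if necessary, define
$$\|\eta\|_\loc^2=|\eta(\vx)|^2+\int_\G e^{-cx}|\eta|^2,\qquad \NN=\|\eta\|_\loc^2+|\Gamma|^2 .$$
Differentiate the orthogonality conditions and use \eqref{res}. This gives $|\chi|\le C\NN^{1/2}+C\ve|\chi|$. The bracket in \eqref{eta} is $O(|\Phi|^{\min(1,2\mu)}|\eta|)$. Hence
\begin{equation}\label{F}
|\chi|\le C\NN^{1/2},\qquad |F|\le Ce^{-cx}\big(|\eta|+\NN^{1/2}\big).
\end{equation}

\begin{lemma}\label{lem:vir}
Let $B$ be large and $B\ve^\mu$ small, and put $g=e^{-x/(2B)}\eta$. Then, with $C$ independent of $B$ and $t_1$,
$$\int_0^{t_1}\|g'\|_{L^2}^2\,dt\le CB\ve^2+C\int_0^{t_1}\NN\,dt .$$
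\end{lemma}

\begin{proof}
Let $\psi=B(1-e^{-x/B})$ and $\mathcal I=\Im\int_\G\psi\bar\eta\eta'$, so that $|\mathcal I|\le B\ve^2$. Since $\psi(0)=0$, integration by parts gives
$$\dot{\mathcal I}=2\|g'\|^2-\Big(\alpha+\frac N{2B}\Big)|\eta(\vx)|^2-\frac{\mu}{\mu+1}\int e^{\mu x/B}|g|^{2\mu+2}+\Re\int\bar F(2\psi\eta'+\psi'\eta).$$
At the $H^1$ level this is justified by mollifying \eqref{eta} in time. Let $P=\int e^{\mu x/B}|g|^{2\mu+2}$. As in \cite{kmm}, another integration by parts, whose boundary term is negative, yields
$$P\le CB\int e^{\mu x/B}|g|^{2\mu+1}|g'|\le CB\|\eta\|_\infty^\mu P^{1/2}\|g'\| .$$
So $P\le CB^2\ve^{2\mu}\|g'\|^2$. By \eqref{F} and $\psi\le x$, the last term in $\dot{\mathcal I}$ is at most $C\NN^{1/2}(\|g'\|+\NN^{1/2})$ in modulus. Hence $\dot{\mathcal I}\ge\|g'\|^2-C\NN$.
\end{proof}

A wave leaving through the edges would make $\int\|g'\|^2dt$ grow like $B$. The next lemma turns this observation into an estimate.

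\begin{lemma}\label{lem:key}
If $\ve$ is small enough, then $\int_0^\infty\NN\,dt\le1$.
\end{lemma}

\begin{proof}
Otherwise there is a sequence of solutions with $\ve\to0$, and there are times $t_1$ with $\int_0^{t_1}\NN\,dt=1$. We omit the index of the sequence and pass to subsequences freely. Since $\sup\NN\to0$, we have $t_1\to\infty$. Let $B\to\infty$ so slowly that $B\ve^\mu+B\ve^2\to0$. Then $\int_0^{t_1}\|g'\|^2dt\le C$.

\smallskip
\emph{Step 1: $\Gamma_\ell$ oscillates at frequency $\ell$.} Let $\Gamma^k=\WW^k\Gamma_\ell$ and $x_k=\|\Gamma^k\|_{L^2(0,t_1)}$. By \eqref{F},
$$\partial_t\Gamma^k=i\ell(\om)\Gamma^k+\Gamma^{k+1}+O(\ve\NN^{1/2}).$$
We have $x_0\le1$. Since $\WW$ raises the degree, \eqref{res} gives $x_{k_0}=o(1)$ for some fixed $k_0$. Put $X=\max(1,x_1,\dots,x_{k_0})$. Integrating the derivative of $\Re\langle\Gamma^{k-1},\Gamma^k\rangle$, we get
$$x_k^2\le x_{k-1}x_{k+1}+o(X^2),\qquad 1\le k<k_0 .$$
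By downward induction, $x_k=o(X)$ for all $1\le k\le k_0$. Hence eventually $X=1$, and $x_1=o(1)$. It follows that
\begin{equation}\label{osc}
\|(\partial_t-i\ell)\Gamma_\ell\|_{L^2(0,t_1)}\longrightarrow0 .
\end{equation}

\smallskip
\emph{Step 2: choice of one frequency.} Multiply by a cutoff supported in $[0,t_1]$, equal to $1$ on $[1,t_1-1]$ and with bounded derivative. Denote by $\hat\eta(\nu)$, $\hat g(\nu)$ and $\hat\Gamma_\ell(\nu)$ the resulting Fourier transforms in time of $\vec\eta$, $\vec g$ and $\Gamma_\ell$. Since $\sup\NN\to0$, the cutoff produces only vanishing errors. Moreover $\dot\theta\to1$ uniformly, and $f(\Phi+\eta)-f(\Phi)=f'(Q)\eta+o(1)|\eta|$. So \eqref{eta}, \eqref{res}, the orthogonality conditions and \eqref{osc} give
\begin{equation}\label{four}
\LL(\nu)\hat\eta+\sum_\ell\hat\Gamma_\ell+\sigma_3\hat\xi=e_1,\qquad
\langle\sigma_3\hat\eta,\cdot\rangle|_\TT=e_2,\qquad (\nu-\ell)\hat\Gamma_\ell=e_{3,\ell}.
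\end{equation}
Here $\hat\xi(\nu)\in\TT$ comes from $\Xi$, and the first equation holds weakly on $\G$. Let $\mathcal R(\nu)$ be the sum of the squared norms of the errors, with $e_1$ measured in $L^2(e^{-cx}dx)$. Let
$$\mathcal B(\nu)=\|\hat g'\|_{L^2}^2+\|\hat\eta\|_\loc^2+|\hat\xi|^2+|\hat\Gamma|^2 .$$
By Plancherel's theorem, $\int\mathcal B\,d\nu\le C$ and $\int\mathcal R\,d\nu\to0$.

There are two cases. In Case 1, $\int_0^{t_1}|\Gamma|^2dt$ is bounded below, and we put $\mathcal P=|\hat\Gamma|^2$. In Case 2 it tends to zero. We then absorb the $\hat\Gamma_\ell$ into $e_1$ and put $\mathcal P=\|\hat\eta\|^2_\loc$.

In both cases $\int\mathcal P\,d\nu$ is bounded below. Choose $\delta\to0$ with $\int\mathcal R\,d\nu\le\delta$. There is then a value of $\nu$ at which $\mathcal B+\mathcal R/\delta<C\mathcal P$. We evaluate \eqref{four} at this $\nu$ and divide by $\mathcal P^{1/2}$.

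\smallskip
\emph{Step 3: the limit.} After this normalization $\|\hat g'\|_{L^2}\le C$, and so $|\hat\eta(x)|\le Ce^{x/(2B)}(1+\sqrt x)$. Thus $\hat\eta$ converges, locally uniformly and in the norm $\|\cdot\|_\loc$, to some $\phi$. Because $B\to\infty$, we have $\phi'\in L^2$. Also $\hat\xi\to\xi\in\TT$ and $\phi\perp\sigma_3\TT$.

In Case 1, the last equation in \eqref{four} forces $\nu\to\ell$ for some $\ell$ with $|\ell|>1$. Then $\hat\Gamma_\ell$ tends to a nonzero $\gamma\in W_\ell$, and the other $\hat\Gamma_{\ell'}$ tend to zero. By Remark \ref{rem:T}, $\sigma_3\xi=\LL(\ell)\xi_1$ with $\xi_1\in\TT$. Hence $\LL(\ell)(\phi+\xi_1)=-\gamma$, which contradicts Proposition \ref{prop:prof}.

In Case 2, $\phi\ne0$. Testing \eqref{four} against a fixed compactly supported function not orthogonal to $\sigma_3\phi$ shows that $\nu$ is bounded. In the limit, $\LL(\nu)\phi+\sigma_3\xi=0$. Pairing with $\TT$ and using $\LL(\nu)\TT\subset\sigma_3\TT$ gives $\xi=0$. By Remark \ref{rem:T}, $\phi\in\TT$. Since $\phi\perp\sigma_3\TT$, we get $\phi=0$, a contradiction.
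\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
The function $z(t)$ is Lipschitz. So is $\int e^{-cx}|\eta|^2$, because $\eta$ is bounded in $H^1$ and $\partial_t\eta$ is bounded in its dual. By Lemma \ref{lem:key} and \eqref{res}, both tend to zero. With the $H^1$ bound, this gives $\eta\to0$ uniformly on bounded sets.

By \eqref{eta} and \eqref{F}, $\big|\frac d{dt}\|\eta\|_{L^2}^2\big|\le C\NN$, so $\|\eta\|_{L^2}$ has a limit. The orthogonality condition for $h=i\Phi$ gives $\|\Psi\|_{L^2}^2=\|\Phi\|_{L^2}^2+\|\eta\|_{L^2}^2$. Since mass is conserved and $z\to0$, $M(\om(t))$ converges. As $M'(1)>0$, $\om(t)$ tends to some $\om_+$, and \eqref{as} follows.
\end{proof}

\noindent
{\em Proof of Theorem 1.} Let $\mathcal E$ be the set of $\om\in I$ for which $\Psi_\om$ is not asymptotically stable. It is countable by Propositions \ref{prop:gen} and \ref{prop:main}. Its complement in $I$ is open, because all waves in $I$ are orbitally stable and $\om\mapsto\Psi_\om$ is continuous in $H^1(\G)$. \qed

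\medskip\noindent
{\em Proof of Theorem 1$'$.} By Proposition \ref{prop:main}, it is enough to exclude nonzero bounded solutions of $\LL(\ell)\phi=0$ for $0<\ell\le1$. In the Robin case, for $\mu\le1$, Lemma \ref{lem:darboux} and integration by parts give
\begin{equation}\label{barg}
\int_\zeta^\infty(g'^2+h'^2)+\tau(g^2+h^2)(\zeta)\le(1-\mu)\int_\zeta^\infty S^2(g^2+h^2).
\end{equation}

Let $\mu=1$. Then \eqref{barg} excludes Robin solutions. With $k_\pm=\sqrt{1\pm\ell}$, the bounded solutions $(a,b)$ on an edge are spanned by
$$e^{-k_+y}\big((k_++T)^2,\,-S^2\big),\qquad e^{-k_-y}\big(-S^2,\,(k_-+T)^2\big).$$
A Dirichlet solution requires $(k_++\tau)(k_-+\tau)=1-\tau^2$. The left side is at least $\tau(\sqrt2+\tau)$. This exceeds $1-\tau^2$ when $\tau^{-2}<3+\sqrt5$.

Let $\mu<1/2$. The hypothesis gives $1-\tau\le\mu^2/2$ and $\tau\ge7/8$. Therefore
$$\int_\zeta^\infty(y-\zeta)S^2=\frac1{\mu^2}\log\frac2{1+\tau}\le\frac4{15},\qquad \frac1\tau\int_\zeta^\infty S^2=\frac{1-\tau}{\mu\tau}\le\frac27 .$$
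We have $g(y)^2\le(\tau^{-1}+y-\zeta)\big(\tau g(\zeta)^2+\|g'\|^2\big)$, and likewise for $h$. So \eqref{barg} forces $g=h=0$. A Dirichlet solution of \eqref{XY} satisfies $X(y)^2\le(y-\zeta)\|X'\|^2$, and likewise for $Y$. Hence
$$\int(X'^2+Y'^2)\le3\int S^2(X^2+Y^2)\le\frac45\int(X'^2+Y'^2),$$
and it vanishes too. \qed

\end{document}
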